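\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\numberwithin{equation}{subsection}

\newcommand{\inj}{\operatorname{inj}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\reals}{{\mathbb R}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}

\begin{document}
\title[Oscillations of the Weyl remainder]{Large oscillations of the remainder in Weyl's law in negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every compact negatively curved surface the remainder in Weyl's law is
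$\Omega_\pm\big(\sqrt{\ln\lambda\,\ln\ln\ln\lambda/\ln\ln\lambda}\,\big)$, with an absolute constant. This improves the estimate of Jakobson, Polterovich and Toth, by a power of $\ln\lambda$ whenever the curvature is not constant, and it also improves Hejhal's estimate for hyperbolic surfaces. The same bound holds for the oscillatory error term in every dimension. For a Baire generic metric on a surface we obtain much more: the remainder exceeds any prescribed subpolynomial function in the $C^\infty$ category, and a power of $\lambda$ in the $C^k$ category for large $k$. The proofs combine a long-time trace formula, thermodynamic formalism and the resonance method.
\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Weyl's law}
Throughout the paper $X$ is a closed connected Riemannian manifold of dimension $n\ge2$ whose sectional curvatures lie in $[-K_1^2,-K_2^2]$, where $K_1\ge K_2>0$. Denote by $0=\lambda_0<\lambda_1\le\dots$ the eigenvalues of its Laplacian $\Delta$, and put $N(\lambda)=\#\{i:\sqrt{\lambda_i}\le\lambda\}$. When $X$ is a surface, the remainder in Weyl's law is
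$$
R(\lambda)=N(\lambda)-\frac{\operatorname{Area}(X)}{4\pi}\lambda^2 .
$$
B\'erard \cite{Be} proved that $R(\lambda)=O(\lambda/\ln\lambda)$. We are concerned with estimates in the opposite direction. For a positive function $f$, we write $R=\Omega(f)$ if $\limsup_{\lambda\to\infty}|R|/f>0$, and $R=\Omega_\pm(f)$ if both $\limsup R/f$ and $\limsup(-R)/f$ are positive.

\subsection{Thermodynamic formalism and earlier bounds}
For $\xi$ in the unit tangent bundle $SX$, let $\cH(\xi)$ be the trace of the second fundamental form of the unstable horosphere of $\xi$. This is the Sinai--Ruelle--Bowen potential of the geodesic flow. It is H\"older continuous, and $(n-1)K_2\le\cH\le(n-1)K_1$. Let
$$
P(f)=\sup_\mu\Big(h_\mu+\int f\,d\mu\Big)
$$
be the topological pressure, where $\mu$ runs over the invariant probability measures and $h_\mu$ is the entropy of $\mu$. Then $h=P(0)$ is the topological entropy. Moreover $P(-\cH)=0$, and the unique equilibrium state of $-\cH$ is the Liouville measure $\mu_L$ \cite{BR}. We put $h_L=\int\cH\,d\mu_L$.

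On hyperbolic surfaces, lower bounds for $R$ go back to Randol \cite{Ra} and Hejhal \cite[\S17]{Hej}. The sharper one, Hejhal's, is
\begin{equation}\label{hejhal}
R(\lambda)=\Omega_\pm\Big(\sqrt{\ln\lambda/\ln\ln\lambda}\,\Big).
\end{equation}
For surfaces of variable curvature, Jakobson, Polterovich and Toth \cite{JPT} proved that
\begin{equation}\label{jpt}
R(\lambda)=\Omega\Big((\ln\lambda)^{\frac{P(-\cH/2)}{h}-\varepsilon}\Big)\qquad\forall\,\varepsilon>0 .
\end{equation}
To our knowledge these are the best bounds available for general surfaces of the two classes. Far larger ones hold on certain arithmetic surfaces \cite{Hej}.

By convexity of the pressure, $P(-\cH/2)/h\le1/2$. Equality forces $\mu_L$ to have maximal entropy, and by Katok's theorem \cite{Ka} this happens on a surface only in constant curvature.

\subsection{Main result}
Set
$$
\Psi(\lambda)=\sqrt{\frac{\ln\lambda\,\ln\ln\ln\lambda}{\ln\ln\lambda}} .
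$$

\begin{theorem}\label{main}
Let $X$ be a closed negatively curved surface and let $0<\beta<1$. Then for each choice of sign, as $\Lambda\to\infty$,
\begin{equation}\label{bound}
\sup_{\Lambda^\beta\le\lambda\le\Lambda}\pm R(\lambda)\ \ge\ \Big(\frac{\sqrt{1-\beta}}{\pi\sqrt2}-o(1)\Big)\Psi(\Lambda).
\end{equation}
In particular, $\limsup_{\lambda\to\infty}\pm R(\lambda)/\Psi(\lambda)\ge1/(\pi\sqrt2)$.
\end{theorem}

Neither the order of growth nor the constant depends on the metric. If the curvature is not constant, Theorem \ref{main} gains a positive power of $\ln\lambda$ over \eqref{jpt}. In constant curvature it gains the factor $\sqrt{\ln\ln\ln\lambda}$ over \eqref{hejhal}. The function $\Psi$ is the one found by Bondarenko and Seip \cite{BS2}, under the Riemann hypothesis, for the argument of the Riemann zeta function. The two-sided version of their result is due to Chirre and Mahatab \cite{CM}.

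\subsection{Generic metrics}
According to a folklore conjecture recorded in \cite{JPT}, a generic negatively curved surface satisfies
\begin{equation}\label{folklore}
R(\lambda)=O(\lambda^\varepsilon)\qquad\forall\,\varepsilon>0.
\end{equation}
Fix a closed surface of negative Euler characteristic. For $2\le k\le\infty$, let $\cG^k$ be the Baire space of negatively curved $C^k$ metrics on it, with the $C^k$ topology. Write $R_g$ for the remainder of the metric $g$.

\begin{theorem}\label{generic}
{\rm(a)} Let $f$ be a positive continuous function such that $f(\lambda)=O(\lambda^\varepsilon)$ for all $\varepsilon>0$. Then $R_g=\Omega_\pm(f)$ for all $g$ in a residual subset of $\cG^\infty$.

{\rm(b)} There is an integer $k_0$ with the following property. If $k_0\le k<\infty$, then for every $g$ in a residual subset of $\cG^k$ there exists $c>0$ such that $R_g=\Omega_\pm(\lambda^c)$.
\end{theorem}

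Thus \eqref{folklore} is false if ``generic'' means Baire generic in $C^k$ with $k$ large and finite. We do not decide it in $\cG^\infty$, or for measure-theoretic notions of genericity. Part (a) shows, however, that in $\cG^\infty$ its right-hand side cannot be replaced by any single subpolynomial function, for instance $\exp(\ln\lambda/\ln\ln\lambda)$.

\subsection{Lower bound in higher dimensions}
Let $a_j$ be the heat invariants of $X$, so that $\sum_ie^{-s\lambda_i}\sim(4\pi)^{-n/2}\sum_ja_js^{j-n/2}$ as $s\to0^+$. Following \cite{JP,JPT}, define the oscillatory error term by
\begin{equation}\label{osc}
R^{osc}(\lambda)=N(\lambda)-N_0(\lambda),\qquad
N_0(\lambda)=\frac1{(4\pi)^{n/2}}\sum_{0\le j<n/2}\frac{a_j\,\lambda^{n-2j}}{\Gamma(\frac n2-j+1)} .
\end{equation}
For $n=2$ we have $R^{osc}=R$, so the next statement contains Theorem \ref{main}.

\begin{theorem}\label{higher}
On a closed negatively curved manifold of any dimension $n\ge2$, estimate \eqref{bound} holds with $R^{osc}$ in place of $R$.
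\end{theorem}

It was conjectured in \cite[\S5.2]{JPT} that $R^{osc}$ satisfies \eqref{jpt} in all dimensions. Theorem \ref{higher} proves this in a stronger form.

\subsection{Wave trace asymptotics for long times}
For a closed geodesic $\gamma$, let $L_\gamma$ be its length, $L_\gamma^\sharp$ its primitive length and $\cP_\gamma$ its linearized Poincar\'e map. Put
$$
A_\gamma=\frac{L_\gamma^\sharp}{L_\gamma\sqrt{|\det(I-\cP_\gamma)|}},\qquad J_\gamma=\int_\gamma\cH .
$$
We extend $N$, $N_0$ and $R^{osc}$ to $\lambda<0$ as odd functions, and write $\hat w(t)=\int w(u)e^{itu}du$.

\begin{theorem}\label{trace}
There are constants $m=m(n)$ and $C$ such that for all $\lambda,T\ge1$ and every real Schwartz function $w$ with $\supp\hat w\subset[-T,T]$,
$$
\Big|\int R^{osc}(\lambda+u)w(u)\,du-\frac1\pi\sum_\gamma A_\gamma\im\big(e^{i\lambda L_\gamma}\hat w(L_\gamma)\big)\Big|
\le C\|w\|_{L^1}+\frac{Ce^{CT}}{\lambda}\|\hat w\|_{C^m}.
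$$
The sum is over all oriented closed geodesics. There is $k_0=k_0(n)$ such that one constant $C$ serves for all smooth metrics in a small $C^{k_0}$ neighborhood of any negatively curved $C^{k_0}$ metric.
\end{theorem}

This is a variant of the Duistermaat--Guillemin formula \cite{DG}, and we claim no novelty for the method. Versions for logarithmic times appear in \cite{JPT,Mo1} for surfaces and in \cite{Mo2} for Anosov energy levels. Since we need general test functions, all dimensions and uniformity in the metric, we give a proof in section \ref{sec:trace}. As in \cite{Be,Do,JPT}, it uses the Hadamard parametrix on the universal cover.

The proof of \eqref{jpt} aligns the phases $\lambda L_\gamma$ of all geodesics up to a given length by the box principle. We depart from it in two ways.

First, we select geodesics by their instability $J_\gamma$ rather than by their length. This amounts to Parry's synchronizing time change \cite{Pa}. For every metric, the numbers $e^{J_\gamma}$ are distributed like the primes and $A_\gamma\sim e^{-J_\gamma/2}$ for primitive $\gamma$. This is why the pressure disappears from the answer.

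Second, we replace the box principle by the resonance method \cite{So,Ai,BS1}. Our weights are those of Bondarenko and Seip \cite{BS1,BS2}, and the signs are controlled by a positive kernel as in \cite{CM}. We construct the resonator as a Perron--Frobenius eigenvector, a device borrowed from coding theory \cite{FT,NS}. It requires no information on gaps or linear relations in the length spectrum.

For Theorem \ref{generic} we align the phases exactly by changing the metric. The perturbation is the one Schenck \cite{Sc} used to create gaps in the length spectrum; see also \cite{DJ}. Perturbations that affect only the phases of the trace formula are studied in \cite{Mo2}, where it is remarked that aligned phases would make the geodesic sum exponentially large.

\section{Three auxiliary lemmas}

\subsection{Large values of cosine sums}

\begin{lemma}\label{resonance}
Let $F(\lambda)=\sum_{j\in I}\alpha_j\cos(\lambda L_j)$, where $I$ is finite, $\alpha_j\ge0$ and $L_j\in\reals$. Let $I_0\subset I$ be nonempty and let $0<p_j\le1/2$ for $j\in I_0$. Put
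$$
\cE=\sum_{j\in I_0}p_j\ln\frac e{p_j},\qquad q=\max_{j\in I_0}\ln\frac1{p_j}.
$$
Then for all $\tau>0$ and $0<\Lambda_0<\Lambda_1$,
$$
\max_{[\Lambda_0,\Lambda_1]}F\ \ge\ \Big(1-\frac{q\cE}{\tau^2}\Big)\sum_{j\in I_0}\alpha_j\sqrt{p_j(1-p_j)}
-4e^{\cE+q+\tau}\frac{\Lambda_0}{\Lambda_1}\sum_{j\in I}\alpha_j .
$$
\end{lemma}

\begin{proof}
Let $\mathbf S$ be a random subset of $I_0$ that contains each $j$ independently with probability $p_j$, and put $\pi(S)=\operatorname{Prob}(\mathbf S=S)$. The variable $-\ln\pi(\mathbf S)$ has mean at most $\cE$. Its variance is $\sum p_j(1-p_j)\ln^2\frac{1-p_j}{p_j}\le q\cE$. The family
$$
\cM=\{S\subset I_0:\pi(S)\ge e^{-\cE-q-\tau}\}
$$
is nonempty, and $|\cM|\le e^{\cE+q+\tau}$. Since $\pi(S\cup\{j\})\ge e^{-q}\pi(S)$, Chebyshev's inequality gives
\begin{equation}\label{cheb}
\operatorname{Prob}(\mathbf S\cup\{j\}\in\cM)\ge1-q\cE/\tau^2\qquad(j\in I_0).
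\end{equation}

Define a symmetric matrix $D$ indexed by $\cM$ as follows: $D(S,S')=\alpha_j$ if the symmetric difference $S\triangle S'$ equals $\{j\}$, and $D(S,S')=0$ otherwise. Let $\theta$ be its largest eigenvalue. We test $D$ on the vector $(\sqrt{\pi(S)})_{S\in\cM}$, whose norm is at most $1$. As $p_j\le1/2$, the condition $S\cup\{j\}\in\cM$ implies $S\in\cM$. Also, for $j\notin S$,
$$
\sqrt{\pi(S)\pi(S\cup\{j\})}=\sqrt{p_j(1-p_j)}\,\operatorname{Prob}(\mathbf S\setminus\{j\}=S).
$$
Hence
\begin{equation}\label{theta}
\theta\ge2\sum_{j\in I_0}\alpha_j\sqrt{p_j(1-p_j)}\,\operatorname{Prob}(\mathbf S\cup\{j\}\in\cM).
\end{equation}

By the Perron--Frobenius theorem, $Df=\theta f$ for some unit vector $f$ with nonnegative entries. Put $L_S=\sum_{j\in S}L_j$ and $U(\lambda)=\sum_{S\in\cM}f(S)e^{i\lambda L_S}$. Then
$$
2F(\lambda)U(\lambda)=\sum_{j\in I}\sum_{S\in\cM}\alpha_jf(S)\big(e^{i\lambda(L_S+L_j)}+e^{i\lambda(L_S-L_j)}\big).
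$$
For $j\in I_0$, one of the two frequencies is $L_{S\triangle\{j\}}$. These terms, taken over the pairs with $S\triangle\{j\}\in\cM$, add up to $\theta U$. Therefore $(2F-\theta)|U|^2$ is an exponential sum with nonnegative coefficients.

The function $\Phi(\lambda)=\max(0,1-|\lambda|/\Lambda_1)$ satisfies $\hat\Phi\ge0$ and $\hat\Phi(0)=\Lambda_1$. It follows that
$$
\int(2F-\theta)|U|^2\Phi\,d\lambda\ge0,\qquad\int|U|^2\Phi\,d\lambda\ge\Lambda_1 .
$$
Let $\nu$ be the probability measure proportional to $|U|^2\Phi\,d\lambda$. Since $|U|^2\le|\cM|$, we have $\nu([-\Lambda_0,\Lambda_0])\le2|\cM|\Lambda_0/\Lambda_1$. The function $F$ is even and $|F|\le\sum_I\alpha_j$, so
$$
\frac\theta2\le\int F\,d\nu\le\max_{[\Lambda_0,\Lambda_1]}F+4|\cM|\frac{\Lambda_0}{\Lambda_1}\sum_{j\in I}\alpha_j .
$$
Together with \eqref{cheb} and \eqref{theta}, this proves the lemma.
\end{proof}

\subsection{Counting geodesics by instability}
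The eigenvalues of $\cP_\gamma$ are $\mu_1^{\pm1},\dots,\mu_{n-1}^{\pm1}$, where $|\mu_i|\ge e^{K_2L_\gamma}$ and $\prod|\mu_i|=e^{J_\gamma}$. Hence $J_\gamma$ and $A_\gamma$ do not depend on the orientation of $\gamma$, and $|\det(I-\cP_\gamma)|=e^{J_\gamma}\prod|1-\mu_i^{-1}|^2$. In particular,
\begin{equation}\label{amplitude}
A_\gamma=e^{-J_\gamma/2}\big(1+O(e^{-K_2L_\gamma})\big)\quad\text{for primitive }\gamma .
\end{equation}
The $A_\gamma$ are bounded and the number of closed geodesics grows at most exponentially with the length. So there is a constant $C_0$ such that
\begin{equation}\label{crude}
\sum_{L_\gamma\le T}A_\gamma\le C_0e^{C_0T}\qquad(T\ge0).
\end{equation}

We use three known facts about H\"older functions $f,f_1$ on $SX$.
\begin{itemize}
\item[(i)] If $f>0$ and $P(-f)=0$, then the number of oriented primitive closed geodesics with $\int_\gamma f\le x$ is asymptotic to $e^x/x$. This is the prime orbit theorem \cite{PP} for the time change of the geodesic flow by $f$. That flow has entropy one and is weakly mixing; see \cite[Lemma 2.4, Corollary 2.10 and \S4]{Sa}.
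\item[(ii)] The function $s\mapsto P(f+sf_1)$ is differentiable. Its derivative at $0$ is the integral of $f_1$ against the equilibrium state of $f$ \cite{PP}.
\item[(iii)] If $P(f)<0$, then $\sum_\gamma\exp\int_\gamma f<\infty$ \cite{PP}.
\end{itemize}

\begin{lemma}\label{count}
For $\sigma>0$, let $\cS_\sigma$ be the set of unoriented primitive closed geodesics such that $|h_LL_\gamma-J_\gamma|\le\sigma J_\gamma$. Then, as $x\to\infty$,
$$
\#\{\gamma\in\cS_\sigma:J_\gamma\le x\}\sim\frac{e^x}{2x}.
$$
\end{lemma}

\begin{proof}
No closed geodesic is freely homotopic to its reverse. So by (i) with $f=\cH$, the asymptotic formula holds if the condition $\gamma\in\cS_\sigma$ is dropped. The geodesics with $J_\gamma\le x/2$ are negligible. It remains to bound, for $f_1=\pm(h_L-\cH)$, the number of $\gamma$ with $J_\gamma\le x$ and $\int_\gamma f_1>\sigma x/2$.

Since $\int f_1\,d\mu_L=0$, fact (ii) gives $P(-\cH+sf_1)=o(s)$ as $s\to0$. Put $\delta=s\sigma/4$. For a small fixed $s>0$,
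$$
P(-(1+\delta)\cH+sf_1)\le P(-\cH+sf_1)-\delta\min\cH<0 .
$$
By (iii), the series $\sum_\gamma\exp\big(-(1+\delta)J_\gamma+s\int_\gamma f_1\big)$ converges. Each geodesic under consideration contributes at least $e^{-(1-\delta)x}$ to it, so their number is $O(e^{(1-\delta)x})$.
\end{proof}

\subsection{Separation of closed geodesics in the base}
The following lemma is needed only for Theorem \ref{generic}. It is essentially due to Schenck \cite{Sc}; we include a short proof. From now on $M$ is the universal cover of $X$, $\Gamma$ is the deck group, and $r_0=\inj(X)$.

\begin{lemma}\label{separation}
There is $B=B(n,K_1)$ such that the following holds for all large $T$. Every primitive closed geodesic $\gamma$ with $L_\gamma\le T$ has a point $x_\gamma$ such that the ball of radius $e^{-BT}$ about $x_\gamma$ meets the union of the closed geodesics of length at most $T$ in exactly one diameter. This diameter is traversed once by $\gamma$.
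\end{lemma}

\begin{proof}
Call a lift to $M$ of a closed geodesic of length at most $T$ a \emph{short axis}. Put $B_1=2+K_1^2$. We claim that for large $T$, unit vectors tangent to distinct short axes are at Sasaki distance at least $e^{-B_1T}$.

Suppose not. By the Jacobi equation, the time $t$ map of the geodesic flow has Lipschitz constant at most $e^{(1+K_1^2)|t|/2}$. So the two axes satisfy $d(c_1(t),c_2(t))\le e^{-T}$ for $|t|\le2T$. Choose $\omega_i\in\Gamma$ with $\omega_ic_i(t)=c_i(t+l_i)$ and $0<l_i\le T$. Both $\omega_1\omega_2c_1(0)$ and $\omega_2\omega_1c_1(0)$ lie within $2e^{-T}$ of $c_1(l_1+l_2)$. Since $4e^{-T}<2r_0$, the elements $\omega_1$ and $\omega_2$ commute. Thus they have the same axis, a contradiction.

Now let $c$ be a lift of $\gamma$, let $c'$ be another short axis, and put $\delta=e^{-BT}$. Suppose that $c(s_1)$ and $c(s_2)$ are within $\delta$ of $c'$, where $s_1,s_2\in[0,1]$ and $s_2-s_1\ge3\delta$. The map $(x,y)\mapsto\exp_x^{-1}y\in TM$ is uniformly Lipschitz on $\{d(x,y)\le3\}$. Hence $\dot c(s_1)$ is within $C\delta/(s_2-s_1)$ of a unit vector tangent to $c'$. By the claim, $s_2-s_1\le C\delta e^{B_1T}$. So the set of $s\in[0,1]$ with $d(c(s),c')\le\delta$ has measure at most $C\delta e^{B_1T}$.

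If this set is nonempty, then $c'$ is the axis of an element of $\Gamma$ that moves $c(0)$ by at most $T+4$. By volume comparison there are at most $Ce^{(n-1)K_1T}$ such elements. Take $B=B_1+(n-1)K_1+1$. For large $T$, some point $c(s)$ is then at distance greater than $\delta$ from all other short axes, and its projection is the required point $x_\gamma$.
\end{proof}

\section{Wave trace asymptotics}\label{sec:trace}
This section proves Theorem \ref{trace}. We denote by $Q$ any quantity of the form $Ce^{CT}$, where $C$ may change from line to line. Only a number of derivatives bounded in terms of $n$ will be used.

\subsection{Hadamard parametrix}
Let $e(t,x,y)$ be the kernel of $\cos(t\sqrt\Delta)$ on $M$. Put $r=d(x,y)$, let $\Theta(x,y)$ be the Jacobian of $\exp_x$ at $\exp_x^{-1}y$, and let $\chi_+^a(s)=s_+^a/\Gamma(a+1)$, continued analytically in $a$. We use the parametrix in the following form (\cite{Be}; see also \cite[\S3 and Appendix B]{Ke}). For $\nu_0$ large in terms of $n$,
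\begin{equation}\label{hadamard}
e(t,x,y)=\sum_{\nu=0}^{\nu_0}u_\nu(x,y)\,|t|\,\chi_+^{\nu-\frac{n+1}2}(t^2-r^2)+e_{\nu_0}(t,x,y),
\end{equation}
with these properties:
\begin{itemize}
\item The $u_\nu$ are smooth, and $u_0=\pi^{(1-n)/2}\Theta^{-1/2}$.
\item The covariant derivatives of any fixed order of the $u_\nu$, and those of $r$ on $\{r\ge r_0\}$, are $O(e^{Cr})$.
\item The remainder $e_{\nu_0}$ is $C^1$ and vanishes for $r>|t|$. Both $e_{\nu_0}$ and $\partial_te_{\nu_0}$ are $O(e^{C|t|})$.
\end{itemize}
The wave kernel of $X$ is $\sum_{\omega\in\Gamma}e(t,x,\omega y)$.

These bounds come from the Jacobi equation, the transport equations and energy estimates. Their constants, like all constants in this section, are controlled by $n$, $K_1$, $K_2$, $r_0$, the diameter of $X$, and bounds for finitely many covariant derivatives of the curvature. This gives the last assertion of Theorem \ref{trace}.

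\subsection{The singularity at zero}
Let $W(t)=\Tr\cos(t\sqrt\Delta)$, so that $2W$ is the Fourier transform of the even measure $dN$. Similarly, let $2W_0$ be the Fourier transform of $dN_0$.

For $|t|<2r_0$ only the identity of $\Gamma$ contributes to $W$. On the diagonal, the $\nu$-th term of \eqref{hadamard} is an even homogeneous distribution in $t$ of degree $2\nu-n$. If $2\nu<n$, it is a multiple of the Fourier transform of $|\lambda|^{n-1-2\nu}$. If $2\nu\ge n$, it is a multiple of $|t|^{2\nu-n}$. The coefficients of the terms with $2\nu<n$ are identified by letting $s\to0^+$ in
$$
\sum_ie^{-s\lambda_i}=(4\pi s)^{-1/2}\langle W,e^{-t^2/4s}\rangle,
$$
and they are those of \eqref{osc}. Consequently $W-W_0$ is a Lipschitz function on $[-r_0,r_0]$.

The identity
$$
\frac1\pi\int_\reals\frac{\sin\lambda t}{t}\cos\mu t\,dt=\frac{\sgn(\lambda-\mu)+\sgn(\lambda+\mu)}2
$$
gives
\begin{equation}\label{pairing}
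\int R^{osc}(\lambda+u)w(u)\,du=\frac1\pi\Big\langle W-W_0,\ \frac{\im(e^{i\lambda t}\hat w(t))}{t}\Big\rangle .
\end{equation}
The test function on the right is smooth, even and compactly supported. Fix an even $\psi\in C_0^\infty(-r_0,r_0)$ equal to $1$ on $[-r_0/2,r_0/2]$, and insert $1=\psi+(1-\psi)$ in \eqref{pairing}.

Since $\psi\cdot(W-W_0)$ is Lipschitz, the integral $\int\psi\cdot(W-W_0)\,t^{-1}\sin(\mu t)\,dt$ is bounded uniformly in $\mu\in\reals$. So the part with $\psi$ is $O(\|w\|_{L^1})$. Away from $0$, the distribution $W_0$ is a linear combination of negative powers of $|t|$. By one integration by parts, it contributes $O(Q\lambda^{-1}\|\hat w\|_{C^1})$ to the other part.

What remains is $\frac2\pi\im\langle W,\varphi e^{i\lambda t}\rangle$, where $\varphi=(1-\psi)\hat w/t$ for $t>0$ and $\varphi=0$ for $t\le0$. Since every $L_\gamma$ is at least $2r_0$, Theorem \ref{trace} follows from the next statement.

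\begin{prop}\label{away}
If $\varphi$ is smooth and supported in $[r_0/2,T]$, then for $\lambda\ge1$,
$$
\langle W,\varphi e^{i\lambda t}\rangle=\frac12\sum_\gamma\frac{L_\gamma^\sharp\,\varphi(L_\gamma)e^{i\lambda L_\gamma}}{\sqrt{|\det(I-\cP_\gamma)|}}+O\big(Q\lambda^{-1}\|\varphi\|_{C^m}\big).
$$
\end{prop}

The rest of the section proves this proposition. We normalize $\|\varphi\|_{C^m}=1$.

\subsection{Integration in time}
Choose $\eta\in C_0^\infty(M)$ with $\sum_{\omega\in\Gamma}\eta(\omega x)=1$, and put $\cK(x,y)=\int\varphi(t)e^{i\lambda t}e(t,x,y)\,dt$. Then
\begin{equation}\label{sumomega}
\langle W,\varphi e^{i\lambda t}\rangle=\sum_{\omega\in\Gamma}\int_M\eta(x)\cK(x,\omega x)\,dx .
\end{equation}
Only those $\omega$ contribute for which $d(x,\omega x)\le T$ at some $x\in\supp\eta$, and there are at most $Q$ of them. The identity contributes $O(Q/\lambda)$, by \eqref{hadamard} and an integration by parts in $t$. For the other elements we have $r=d(x,\omega x)\ge2r_0$.

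For $t>0$ we have $\chi_+^a(t^2-r^2)=(t+r)^a\chi_+^a(t-r)$. The Fourier transform of $\chi_+^a$ at $\lambda>0$ equals $e^{i\pi(a+1)/2}\lambda^{-a-1}$. Expanding the smooth factor by Taylor's formula at $t=r$, we obtain for $r\ge2r_0$
\begin{equation}\label{kernel}
\cK(x,y)=e^{i\lambda r}\sum_{j=0}^n\lambda^{\frac{n-1}2-j}b_j(x,y)+O(Q/\lambda).
\end{equation}
The $b_j$ vanish for $r>T$, their derivatives are $O(Q)$, and
\begin{equation}\label{b0}
b_0=\tfrac12(2\pi)^{\frac{1-n}2}e^{-i\pi(n-1)/4}(r^{n-1}\Theta)^{-1/2}\varphi(r).
\end{equation}

\subsection{Stationary phase near an axis}
Fix a contributing element $\omega\ne id$. Let $c$ be its axis, $\gamma$ the corresponding oriented closed geodesic, and $L=L_\gamma$. The function $f(x)=d(x,\omega x)$ is smooth and convex, and it attains its minimum $L$ exactly on $c$. Its derivatives are $O(Q)$ on $\supp\eta$ and in the unit neighborhood of $c$.

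Let $H$ be the Hessian of $f$ on the normal space to $c$ at a point, say $c(0)$. By the second variation formula, $\langle Hv,v\rangle$ is the index form on $[0,L]$ of the Jacobi field $Y$ with $Y(0)=v$ and $Y(L)=d\omega(v)$. This index form is at least $\int_0^L(|Y'|^2+K_2^2|Y|^2)$. It is at most the index form of a field with the same boundary values that is supported within $r_0$ of the endpoints. Since $L\ge2r_0$, it follows that
\begin{equation}\label{hessian}
C^{-1}I\le H\le CI\quad\text{uniformly in }\omega .
\end{equation}
By \eqref{hessian}, the bound on third derivatives, and convexity along geodesics normal to $c$, we get $|\nabla f(x)|\ge Q^{-1}\min(1,d(x,c))$.

Let $b(x)=\eta(x)b_j(x,\omega x)$, and split $\int be^{i\lambda f}dx$ by a cutoff at distance $\delta=Q^{-1}$ from $c$. Away from $c$, repeated integration by parts along $\nabla f/|\nabla f|^2$ gives $O(Q\lambda^{-n})$.

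Near $c$, use Fermi coordinates $(s,y)\in\reals\times\reals^{n-1}$ and substitute $y=\delta z$. If the constant in $\delta$ is chosen suitably, the phases $\delta^{-2}(f(s,\delta z)-L)$ have uniformly bounded derivatives in $z$ and uniformly positive Hessians on $|z|\le2$. So the stationary phase theorem \cite[Theorem 7.7.5]{Ho} applies with parameter $\lambda\delta^2$ and uniform constants. It yields
\begin{equation}\label{stationary}
\int_Mbe^{i\lambda f}dx=\Big(\frac{2\pi}\lambda\Big)^{\frac{n-1}2}e^{i\pi(n-1)/4}e^{i\lambda L}\int_c\frac{b\,ds}{\sqrt{\det H}}+O\big(Q\lambda^{-\frac{n+1}2}\big).
\end{equation}
Hence the terms of \eqref{kernel} with $j\ge1$ contribute $O(Q/\lambda)$.

\subsection{The leading coefficient}
Identify the normal spaces at $c(0)$ and $c(L)$ by $d\omega$, and write $\cP_\gamma:(Y(0),Y'(0))\mapsto(Y(L),Y'(L))$ as a block matrix $(P_{ij})_{i,j=1,2}$. Then $|\det P_{12}|=L^{n-1}\Theta(c(0),c(L))$. For the Jacobi field with $Y(0)=Y(L)=v$ we have $Y'(0)=P_{12}^{-1}(I-P_{11})v$ and $Hv=Y'(L)-Y'(0)$. Thus
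$$
H=P_{21}-(P_{22}-I)P_{12}^{-1}(P_{11}-I).
$$
This is a Schur complement of $\cP_\gamma-I$, so $L^{n-1}\Theta\det H=|\det(I-\cP_\gamma)|$ at every point of $c$. By \eqref{b0} and \eqref{stationary}, the term of \eqref{sumomega} indexed by $\omega$ equals
$$
\frac{\varphi(L)e^{i\lambda L}}{2\sqrt{|\det(I-\cP_\gamma)|}}\int_c\eta\,ds+O(Q/\lambda).
$$
The main term here vanishes for non-contributing $\omega$. The centralizer of $\omega$ is cyclic, generated by a translation of $c$ by $L_\gamma^\sharp$. Therefore the integrals $\int_c\eta\,ds$ add up to $L_\gamma^\sharp$ over the conjugacy class of $\omega$. Nontrivial conjugacy classes correspond bijectively to oriented closed geodesics. Summing over $\omega$ proves Proposition \ref{away}, and with it Theorem \ref{trace}. \qed

\section{Proof of Theorems \ref{main} and \ref{higher}}

\subsection{A positive kernel}
Fix an even Schwartz function $\rho\ge0$ with $\hat\rho\ge0$, $\hat\rho(0)=1$ and $\supp\hat\rho\subset[-1,1]$. For $0<\epsilon<1/2$ and $T\ge1/\epsilon$, define
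\begin{align*}
F_T(\lambda)&=\frac1{2\pi}\sum_\gamma A_\gamma\,\hat\rho\Big(\frac{L_\gamma-T}{\epsilon T}\Big)\cos(\lambda L_\gamma),\\
G_T(\lambda)&=\frac1\pi\sum_\gamma A_\gamma\,\hat\rho\Big(\frac{L_\gamma}{\epsilon T}\Big)\sin(\lambda L_\gamma),
\end{align*}
where the sums are over oriented closed geodesics.

\begin{lemma}\label{transfer}
There is a constant $C$, uniform in the sense of Theorem \ref{trace}, such that for $\lambda\ge1$
$$
\sup_{\lambda/2\le\mu\le3\lambda/2}\pm R^{osc}(\mu)\ \ge\ F_T(\lambda)-|G_T(\lambda)|-C\big(1+e^{CT}/\lambda\big)
$$
whenever the right-hand side is positive.
\end{lemma}

\begin{proof}
Let $w_\pm(u)=\epsilon T\rho(\epsilon Tu)(1\pm\sin Tu)$. Then $w_\pm\ge0$, $\int w_\pm=1$, $\supp\hat w_\pm\subset[-2T,2T]$ and $\|\hat w_\pm\|_{C^m}=O(1)$. For $t>0$,
$$
\hat w_\pm(t)=\hat\rho\Big(\frac t{\epsilon T}\Big)\pm\frac i2\,\hat\rho\Big(\frac{t-T}{\epsilon T}\Big).
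$$
Theorem \ref{trace} therefore gives
$$
\pm\int R^{osc}(\lambda+u)w_\pm(u)\,du=F_T(\lambda)\pm G_T(\lambda)+O(1+e^{CT}/\lambda).
$$
Since $|R^{osc}(\mu)|\le C(1+|\mu|)^n$ and $\epsilon T\ge1$, the range $|u|>\lambda/2$ contributes $O(1)$. On the remaining range, $w_\pm$ is a nonnegative weight of mass at most one.
\end{proof}

\subsection{Choice of the geodesics and their weights}
Fix $0<\kappa<1-\beta$ and $0<\delta<1$. Choose $\epsilon<1/2$ with $C_0\epsilon\le h_L/4$, where $C_0$ is the constant in \eqref{crude}. Then choose $\sigma>0$ such that $\hat\rho(t)\ge1-\delta$ for $|t|\le2\sigma/\epsilon$; in particular $2\sigma<\epsilon$. For large $\Lambda$, define $\ell$, $T$ and $Y$ by
\begin{equation}\label{ell}
e^\ell\,\frac{\ln\ell}{2\ell}=\kappa\ln\Lambda,\qquad T=\frac\ell{h_L},\qquad Y=\frac\ell{\ln\ell}.
\end{equation}
Then $\ell\sim\ln\ln\Lambda$.

Let $I$ be the set of unoriented closed geodesics of length at most $2T$. Pairing each geodesic with its reverse, we write
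$$
F_T(\lambda)=\sum_{\gamma\in I}\alpha_\gamma\cos(\lambda L_\gamma),\qquad
\alpha_\gamma=\frac{A_\gamma}\pi\,\hat\rho\Big(\frac{L_\gamma-T}{\epsilon T}\Big)\ge0 .
$$
Put $y_\gamma=J_\gamma-\ell$ and
$$
I_0=\{\gamma\in\cS_\sigma:1<y_\gamma\le Y\},\qquad p_\gamma=e^{-y_\gamma}y_\gamma^{-2}<\tfrac12\quad(\gamma\in I_0).
$$
For $\gamma\in I_0$ and large $\Lambda$ we have $|h_LL_\gamma-\ell|\le\sigma J_\gamma+Y\le2\sigma\ell$, that is, $|L_\gamma-T|\le2\sigma T$. Hence $I_0\subset I$, and by \eqref{amplitude},
\begin{equation}\label{alpha}
\alpha_\gamma\ge\frac{1-\delta-o(1)}\pi\,e^{-J_\gamma/2}\qquad(\gamma\in I_0).
\end{equation}

By Lemma \ref{count}, the number of $\gamma\in\cS_\sigma$ with $y_\gamma\le y$ is $(1+o(1))e^{\ell+y}/(2\ell)$, uniformly for $1\le y\le Y$. Partial summation gives, for fixed $b\ge1$,
$$
\sum_{\gamma\in I_0}e^{-J_\gamma}y_\gamma^{-b}=\frac{1+o(1)}{2\ell}\int_1^Y\frac{dy}{y^b}+O\Big(\frac1\ell\Big).
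$$
Taking $b=1$ and $b=3/2$, we find
\begin{equation}\label{mertens}
\sum_{\gamma\in I_0}e^{-J_\gamma}\big(y_\gamma^{-1}+O(y_\gamma^{-3/2})\big)=(1+o(1))\frac{\ln\ell}{2\ell}.
\end{equation}

We can now evaluate the quantities in Lemma \ref{resonance}. Since $p_\gamma=e^\ell e^{-J_\gamma}y_\gamma^{-2}$, formulas \eqref{ell} and \eqref{mertens} give
\begin{equation}\label{entropy}
\cE=e^\ell\sum_{\gamma\in I_0}e^{-J_\gamma}\frac{y_\gamma+1+2\ln y_\gamma}{y_\gamma^2}=(\kappa+o(1))\ln\Lambda,\qquad q\le Y+2\ln Y\le\ell .
\end{equation}
Similarly, $e^{-J_\gamma/2}\sqrt{p_\gamma}=e^{\ell/2}e^{-J_\gamma}y_\gamma^{-1}$ and $\sqrt{1-p_\gamma}=1+O(y_\gamma^{-2})$, so
\begin{equation}\label{gain}
\sum_{\gamma\in I_0}e^{-J_\gamma/2}\sqrt{p_\gamma(1-p_\gamma)}=(1+o(1))\,e^{\ell/2}\frac{\ln\ell}{2\ell}=(1+o(1))\sqrt{\frac\kappa2}\,\Psi(\Lambda).
\end{equation}

\subsection{Application of the resonance lemma}
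Apply Lemma \ref{resonance} with $\Lambda_0=2\Lambda^\beta$, $\Lambda_1=\Lambda/2$ and $\tau=(\ln\Lambda)^{2/3}$. By \eqref{entropy} we have $q\cE/\tau^2\to0$. By \eqref{crude} we have $\sum_I\alpha_\gamma=(\ln\Lambda)^{O(1)}$. So the last term in the lemma is at most $\Lambda^{\kappa+\beta-1+o(1)}=o(1)$. In view of \eqref{alpha} and \eqref{gain}, there exists $\lambda\in[2\Lambda^\beta,\Lambda/2]$ with
$$
F_T(\lambda)\ge\frac{1-\delta-o(1)}\pi\sqrt{\frac\kappa2}\,\Psi(\Lambda).
$$
For this $\lambda$ we have $e^{CT}/\lambda=o(1)$. Moreover, by \eqref{crude} and the choice of $\epsilon$,
$$
|G_T(\lambda)|=O(e^{C_0\epsilon T})=O(e^{\ell/4})=o(\Psi(\Lambda)).
$$
Since $[\lambda/2,3\lambda/2]\subset[\Lambda^\beta,\Lambda]$, Lemma \ref{transfer} shows that for each sign
$$
\liminf_{\Lambda\to\infty}\frac1{\Psi(\Lambda)}\sup_{\Lambda^\beta\le\mu\le\Lambda}\pm R^{osc}(\mu)\ge\frac{1-\delta}\pi\sqrt{\frac\kappa2}.
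$$
Letting $\delta\to0$ and $\kappa\to1-\beta$ proves \eqref{bound} for $R^{osc}$. The statement about the upper limit follows by letting $\beta\to0$, because $\Psi$ is eventually increasing. \qed

\section{Remainder estimates for generic metrics}
In this section $n=2$, and $k_0\ge2$ is the integer from Theorem \ref{trace}.

\subsection{Aligning the phases by a conformal change}

\begin{prop}\label{align}
Let $k_0\le k<\infty$ and $g_0\in\cG^k$. There are a neighborhood $\cU$ of $g_0$ in $\cG^k$ and a number $c>0$ with the following property. For every smooth $g\in\cU$ there are smooth metrics $g_\lambda$, converging to $g$ in $C^k$ as $\lambda\to\infty$, such that for large $\lambda$ and both signs
$$
\sup_{\lambda/2\le\mu\le3\lambda/2}\pm R_{g_\lambda}(\mu)\ge\lambda^c .
$$
\end{prop}

\begin{proof}
Choose an open neighborhood $\cU$ on which $K_1$, $K_2$, the constant $B$ of Lemma \ref{separation} and the constant $C$ of Lemma \ref{transfer} are uniform. Put $T=a\ln\lambda$, where $a>0$ is small and depends only on $\cU$ and $k$. Fix a smooth $g\in\cU$. Implied constants below may depend on $g$, but exponents do not.

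Apply Lemma \ref{separation} with $2T$ in place of $T$, and put $\delta=e^{-2BT}$. For each unoriented primitive closed $g$-geodesic $\gamma$ with $L_\gamma\le2T$, choose $\theta_\gamma\in[0,2\pi/\lambda)$ such that $\lambda(L_\gamma+\theta_\gamma)\in2\pi\mathbb Z$. Let $b\in C_0^\infty(-1/2,1/2)$ be even, nonnegative, constant near $0$ and of integral one. Define
$$
v(x)=\sum_\gamma\frac{\theta_\gamma}\delta\,b\Big(\frac{d(x,x_\gamma)}\delta\Big),\qquad g_\lambda=(1+v)^2g .
$$
The points $x_\gamma$ are $\delta$-separated, so the summands have disjoint supports. Hence
$$
\|v\|_{C^k}=O(\lambda^{-1}\delta^{-k-1})=O(\lambda^{-1/2})
$$
provided $2aB(k+1)\le1/2$. In particular $g_\lambda\to g$ in $C^k$, and $g_\lambda\in\cU$ for large $\lambda$.

Each of these geodesics $\gamma$ meets $\supp v$ only along a diameter of its own ball, where $\nabla v$ is tangent to $\gamma$. So, up to parametrization, $\gamma$ is also a geodesic of $g_\lambda$, and its new length is exactly $L_\gamma+\theta_\gamma$. Since $g_\lambda\ge g$, a free homotopy class of $g_\lambda$-length at most $2T$ has $g$-length at most $2T$. Each class contains a unique closed geodesic. It follows that every closed $g_\lambda$-geodesic of length at most $2T$ has length in $(2\pi/\lambda)\mathbb Z$.

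Form the sums $F_T$ and $G_T$ for $g_\lambda$, with $\epsilon=1/4$. We have just shown that $G_T(\lambda)=0$ and that all the cosines in $F_T(\lambda)$ equal $1$. Choose $\sigma>0$ such that $\hat\rho(t)\ge1/2$ for $|t|\le8\sigma$. In $F_T(\lambda)$ we keep only the geodesics that, with respect to $g$, belong to $\cS_\sigma$ and satisfy $h_LT-1<J_\gamma\le h_LT$. By Lemma \ref{count} their number is at least a constant times $e^{h_LT}/T$. For large $\lambda$ their $g_\lambda$-lengths are within $2\sigma T$ of $T$.

Along such a geodesic, parametrized by $g$-arclength, the Jacobi equations of $g$ and $g_\lambda$ are first order $2\times2$ systems whose coefficients differ by $O(\|v\|_{C^2})$. By Gronwall's inequality the two Poincar\'e maps differ by $O(e^{C'T}\lambda^{-1/2})$, where $C'$ depends only on $K_1$. This is $o(1)$ if $a$ is small. Since $\det(I-\cP_\gamma)=2-\Tr\cP_\gamma$, it follows from \eqref{amplitude} that the amplitude of $\gamma$ for $g_\lambda$ is at least a constant times $e^{-h_LT/2}$. As $h_L\ge K_2$, we obtain
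$$
F_T(\lambda)\ge c_g\,\frac{e^{h_LT/2}}T\ge c_g\,\frac{\lambda^{aK_2/2}}{a\ln\lambda}
$$
with some $c_g>0$. Finally, $e^{CT}\le\lambda$ if $a$ is small. Lemma \ref{transfer} now proves the proposition with $c=aK_2/3$.
\end{proof}

\subsection{Proof of Theorem \ref{generic}}
For a positive continuous function $f$ and an integer $j\ge1$, put
$$
V_j^\pm(f)=\{g:\ \pm R_g(\mu)>jf(\mu)\text{ for some }\mu>j\}.
$$
Since $R_g$ is right-continuous, $\mu$ can be chosen so that $\mu^2$ is not an eigenvalue of $g$. The area and, by the min-max principle, each eigenvalue depend continuously on $g$ in the $C^0$ topology. Hence $V_j^\pm(f)$ is open in every $\cG^k$. A metric that lies in all of these sets satisfies $R_g=\Omega_\pm(f)$.

(a) Every neighborhood of a metric $g\in\cG^\infty$ contains all smooth metrics in some $C^k$ ball about $g$, with $k_0\le k<\infty$. Apply Proposition \ref{align} with $g_0=g$. Since $f(\mu)=O(\mu^{c/2})$, for large $\lambda$ the metric $g_\lambda$ lies in this ball and in $V_j^+(f)\cap V_j^-(f)$. So the sets $V_j^\pm(f)$ are open and dense in $\cG^\infty$, and their intersection is residual.

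(b) Let $\cU$ and $c$ be as in Proposition \ref{align}, and put $f(\mu)=\mu^{c/2}$. Smooth metrics are dense in $\cU$, so each $V_j^\pm(f)\cap\cU$ is open and dense in $\cU$. Thus $R_g=\Omega_\pm(\lambda^{c/2})$ outside a meager subset of $\cU$. The space $\cG^k$ is separable and metrizable, so countably many such neighborhoods cover it. This completes the proof. \qed

\end{document}
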